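\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\Sph{{\mathbb S}^{n-1}}
\def\Op{\operatorname{Op}}
\def\Id{\operatorname{Id}}
\def\Ac{\mathcal A}
\def\Kc{\mathcal K}
\def\Mc{\mathcal M}
\def\Ic{\mathcal I}
\def\Ec{\mathcal E}
\def\ip#1{\langle #1\rangle}

\title[Strichartz estimates for hyperbolic systems]{Strichartz estimates for symmetric hyperbolic systems with arbitrary multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Symmetric hyperbolic $N\times N$ systems with smooth variable coefficients are studied with no assumption on the crossings of their characteristics. It is shown that scale invariant Strichartz estimates hold if and only if the characteristic polynomial is uniformly free of linear factors. They then hold, without loss of derivatives, for $N/p+1/q<1/2$. This range is sharp up to its boundary for every $N\ge2$ and every dimension $n\ge2$. More generally, $N$ may be replaced by the order of contact of the characteristic variety with hyperplanes. Estimates in a smaller range are obtained for Lipschitz coefficients.
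\end{abstract}

\maketitle

\section{Introduction}

Let $n,N\ge2$, let $X=(t,x)\in\R^{1+n}$, and let
\[
L=\partial_t+\sum_{i=1}^nA_i(X)\partial_{x_i}+B(X),
\]
where $A_i$ and $B$ are $N\times N$ matrices and the $A_i$ are Hermitian. Unless stated otherwise, the coefficients are bounded with all their derivatives. We ask which operators $L$ satisfy the Strichartz estimate
\begin{equation}\label{str}
\|u\|_{L^p(J;L^q)}\le C\big(\|u(t_0)\|_{H^s}+\|Lu\|_{L^1(J;H^s)}\big),
\quad s=n\Big(\frac12-\frac1q\Big)-\frac1p,
\end{equation}
uniformly over the intervals $J=[t_0,t_0+1]$, and for which $p,q$. This value of $s$ is dictated by scaling, and is smaller by $1/p$ than the one given by Sobolev embedding.

For the wave equation such estimates go back to Strichartz \cite{St}. They were extended to smooth coefficients in \cite{Kap}, \cite{MSS}, and to rough ones by Smith \cite{Sm} and Tataru \cite{Ta}. Systems with smooth characteristics of constant multiplicity reduce to scalar equations, for which one has the results of Koch and Tataru \cite{KT}. Characteristics with degenerate curvature were studied by Sugimoto \cite{Su}.

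Multiple characteristics, however, cannot be avoided. Lax \cite{Lax} showed that every real system with $n=3$ and $N\equiv2\pmod4$ has them. At such points the eigenvalues of the symbol $A(X,\xi)=\sum A_i(X)\xi_i$ are in general only Lipschitz, and the eigenprojections are discontinuous. For constant coefficients the Fourier transform is still available. In that case solutions decay in $L^\infty$ exactly when the characteristic variety contains no hyperplane \cite[Chapter 3]{Ra}, and rates of decay for various classes of equations were found by Liess \cite{Li} and by Ruzhansky and Smith \cite{RS}. Strictly hyperbolic systems with coefficients depending only on time were treated in \cite{RW}. For coefficients depending on $x$, the closest results are those of Schippa \cite{Sc} and of Schippa and Schnaubelt \cite{SS}. They concern Maxwell's equations in rough media of a prescribed structure, and in the anisotropic cases they involve a loss of derivatives. As far as we know, for general systems with variable coefficients and variable multiplicities, \eqref{str} was not known for any $p<\infty$.

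The purpose of this paper is to prove \eqref{str} under an algebraic condition on the frozen symbols alone. Let $\Kc$ be the closure of the set of symbols $A(X,\cdot)$, $X\in\R^{1+n}$. It is compact. Let $m\ge2$ be an integer.

\medskip\noindent
{\bf Condition $\mathrm D_m$.} There is $r$, $0\le r<N$, such that for every $A\in\Kc$ we have $\det(\tau-A(\xi))=\tau^rP_A(\tau,\xi)$ with a polynomial $P_A$, and
\begin{itemize}
\item[(i)] if $r>0$, then $P_A(0,\xi)\ne0$ for $\xi\ne0$;
\item[(ii)] for every $v\in\R^n$, the polynomial $Q_{A,v}(\xi)=P_A(v\cdot\xi,\xi)$ vanishes to order at most $m$ at each $\xi\ne0$.
\end{itemize}

\medskip
The basic case is $r=0$, $m=N$. Then the condition says exactly that $\det(\tau-A(\xi))$ has no linear factor for $A\in\Kc$. We allow $r>0$ to include systems with static modes. Nothing is assumed about smooth diagonalization, the shape of the set of multiplicities, or Poisson brackets.

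Let us explain the proof informally. At frequency $1/h$ we measure the set of times at which the solution reaches a fraction $\theta^{1/2}$ of the Sobolev bound, and we show that its size is essentially at most $h\theta^{-m}$. We split the solution according to the gap $\rho$ between eigenvalues, with the threshold $T\approx\theta^{m/2}$. Below the threshold no parametrix is used. One commutation with the scaling vector field gives a dispersive estimate on intervals of length $T$, with an error too small to matter at the level $\theta$. Above the threshold there is a scalar parametrix for time $\rho$, so $1/\rho$ intervals have to be summed. But Condition $\mathrm D_m$ forces an eigenvalue with a small gap to be more curved, by a factor $1/\rho$, and the two effects cancel. The curvature may change sign along rays and make them refocus. We handle this by sorting the rays into a small number of classes within which refocusing is impossible.

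Several ingredients have precedents. The large values argument is that of Hal\'asz and Montgomery \cite{Mo}. Short time intervals compensated by a gain at subcritical exponents appear in \cite{KST} and \cite{BSS}. Vector fields were used for Strichartz estimates by Klainerman \cite{Kl}. In Lemma \ref{l:exc} we split a sublevel set according to the first large derivative, and bound the number and the length of its components separately, as in \cite[Section 5]{KR}. We count the components by Yomdin's method of semialgebraic approximation \cite{Yo}; see also \cite{BGZZ}.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the small parameters, and $|E|$ for Lebesgue or surface measure. We put $\Ac=\{1/8\le|\xi|\le8\}$. A family of sets, or of functions, is called \emph{tame} if its members, or their graphs, are described by a bounded number of polynomial inequalities of bounded degree, with arbitrary coefficients. By the Tarski--Seidenberg theorem \cite{BCR}, tameness is preserved by first order definitions, in particular by algebraic operations and differentiation. A tame set meets every line in $O(1)$ intervals.

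\section{Main results}

If $r=0$ we put $\Pi=\Id$. If $r>0$, let $\Pi(X,\xi)$ be the orthogonal projection onto the range of $A(X,\xi)$. It is smooth for $\xi\ne0$, and we cut it off near $\xi=0$ to define $\Pi(X,D_x)$.

\begin{theorem}\label{th:main}
Assume Condition $\mathrm D_m$. Let $2<p,q<\infty$ satisfy
\begin{equation}\label{adm}
\frac mp+\frac1q<\frac12,
\end{equation}
and let $s=n(1/2-1/q)-1/p$. Then, uniformly over $J=[t_0,t_0+1]$,
\[
\|\Pi(X,D_x)u\|_{L^p(J;L^q)}\le C\big(\|u(t_0)\|_{H^s}+\|Lu\|_{L^1(J;H^s)}\big).
\]
If $q=\infty$, or if equality holds in \eqref{adm}, the same is true with any larger $s$.
\end{theorem}

Both the hypothesis and the range are optimal in the following sense.

\begin{theorem}\label{th:sharp}
{\rm (a)} If $\det(\tau-A(\xi))$ has a linear factor for some $A\in\Kc$, then \eqref{str} fails for all $p<\infty$ and $q\ge2$.

{\rm (b)} For all $n,N\ge2$ there is a real symmetric $N\times N$ system with constant coefficients and no linear factor for which \eqref{str} fails whenever $N/p+1/q>1/2$.
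\end{theorem}

\begin{corollary}
For a symmetric hyperbolic $N\times N$ system the following are equivalent:
\begin{itemize}
\item[(i)] $\det(\tau-A(\xi))$ has no linear factor for any $A\in\Kc$;
\item[(ii)] estimate \eqref{str} holds for some $p<\infty$ and $q\ge2$;
\item[(iii)] estimate \eqref{str} holds for all finite $p,q$ with $N/p+1/q<1/2$.
\end{itemize}
\end{corollary}

The sharpness concerns the class of systems, and a particular system may admit a larger range. We do not know whether the arbitrarily small loss on the boundary of \eqref{adm} can be removed.

A part of the proof needs only one derivative of the coefficients. From now on $\chi$ is a real radial $C^\infty$ function supported in $1/2\le|\xi|\le2$.

\begin{theorem}\label{th:lip}
Let the $A_i$ be bounded and Lipschitz, let $B$ be bounded, and assume Condition $\mathrm D_m$ with $r=0$. Then for $p>4m$, $0<h\le1$ and unit intervals $J$,
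\[
\|\chi(hD_x)u\|_{L^p(J;L^\infty)}\le Ch^{-n/2+1/p}\big(\|u\|_{L^\infty(J;L^2)}+\|Lu\|_{L^1(J;L^2)}\big).
\]
\end{theorem}

\noindent
{\bf Example 1.} Suppose that $A(\xi)$ has the same rank $d>0$ for all $A\in\Kc$ and $\xi\ne0$, as is the case for uniformly elliptic $A$. Take $r=N-d$. A factor $\tau-v\cdot\xi$ of $P_A$ would give $P_A(0,\xi)=0$ for $\xi\perp v$, which is impossible. So Condition $\mathrm D_d$ holds automatically.

\medskip\noindent
{\bf Example 2.} The equations of elasticity in $\R^3$, written for velocity and stress and conjugated by the square root of the symmetrizer, have $N=9$ and $d=6$. The kernel of the symbol has no velocity component. Hence the velocity satisfies the estimates without loss for $6/p+1/q<1/2$ in every smooth anisotropic medium with uniformly positive density and stiffness. Acoustic axes are allowed to move, merge and disappear from point to point.

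\medskip\noindent
{\bf Example 3.} The order $m$ can be smaller than the degree. The Fresnel surface of a biaxial crystal has four nondegenerate conical points, and a nonzero principal curvature at every other point \cite{Li}, \cite{MS}. So smooth uniformly biaxial media satisfy Condition $\mathrm D_2$.

\section{Large values of solutions}

In this section we reduce Theorems \ref{th:main} and \ref{th:lip} to two propositions. Both rest on the following principle.

\begin{lemma}\label{l:large}
Let $0<\sigma<1$, let $E\subset\R$ have finite measure, and let $e_t$, $t\in E$, be a bounded measurable family in a Hilbert space such that
\[
|\ip{e_t,e_{t'}}|\lesssim\theta+(\beta/|t-t'|)^\sigma .
\]
Then $\int_E|\ip{f,e_t}|\,dt\lesssim\theta^{1/2}(|E|+\beta\theta^{-1/\sigma})\|f\|$.
\end{lemma}

\begin{proof}
The integral is at most $\|f\|\,\|\int_Ec(t)e_t\,dt\|$ for some $c$ with $|c(t)|=1$. The square of the last norm is bounded by a constant times
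\[
\theta|E|^2+\beta^\sigma|E|^{2-\sigma}
=\theta\big(|E|^2+(\beta\theta^{-1/\sigma})^\sigma|E|^{2-\sigma}\big).\qedhere
\]
\end{proof}

Let $L_0$ be the operator $L$ with $B$ replaced by $B_0=\frac12\sum\partial_{x_i}A_i$. Its propagator $U(t,t')$ is unitary on $L^2$. We work on $[0,1]$ with a solution $u(t)=U(t,0)f$, $\|f\|_{L^2}=1$. We use the unitary semiclassical Fourier transform and the left quantization,
\[
\hat f(\xi)=(2\pi h)^{-n/2}\int e^{-ix\cdot\xi/h}f\,dx,\qquad
\Op(\psi)f=(2\pi h)^{-n/2}\int e^{ix\cdot\xi/h}\psi\hat f\,d\xi,
\]
and put
\[
\Mc_\psi(t)=(2\pi h)^{n/2}\|\Op(\psi)u(t)\|_{L^\infty}.
\]
If $\psi(X,\xi)$ is bounded and supported in $\xi\in\Ac$, then $\Mc_\psi\lesssim1$.

Let $a_j(X,\xi)$, $1\le j\le N-r$, be the ordered roots of $P_{A(X,\cdot)}$. Let $\Pi_j$ be the eigenprojection for $a_j$ divided by its multiplicity, so that $\sum\Pi_j=\Pi$. Let $\gamma_j(X,\xi)$ be the distance from $a_j$ to the other $N-1$ eigenvalues of $A(X,\xi)$, divided by $|\xi|$. The functions $a_j$ and $\gamma_j$ are Lipschitz on $\R^{1+n}\times\Ac$, and tame in $\xi$ uniformly in $X$.

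Let $S(\rho)$ be the class of symbols satisfying $|\partial_{X,\xi}^\alpha\psi|\lesssim\rho^{-|\alpha|}$ for all $\alpha$. Lemma \ref{l:cut} provides functions $\kappa_{j,\rho}$, homogeneous of degree zero, equal to $1$ where $\gamma_j\ge\rho$ and to $0$ where $\gamma_j\le\rho/2$, such that $\kappa_{j,\rho}$ and $\kappa_{j,\rho}\Pi_j$ belong to $S(\rho)$ on $\Ac$.

Fix real numbers $\mu>m$ and $0<\epsilon<1/4$. For small $\theta>0$ put $T=\theta^{\mu/2}$ and write
\begin{equation}\label{dec}
\chi\Pi=\psi_0+\sum_j\sum_{\rho=T,2T,4T,\dots}\psi_{j,\rho},
\end{equation}
where
\[
\psi_0=\chi\sum_j(1-\kappa_{j,T})\Pi_j,\qquad
\psi_{j,\rho}=\chi(\kappa_{j,\rho}-\kappa_{j,2\rho})\Pi_j .
\]
Only $O(\log(1/\theta))$ terms are nonzero, and they have $\rho\lesssim1$. Note that $\psi_0=\chi\Pi-\chi\sum\kappa_{j,T}\Pi_j\in S(T)$. The first proposition deals with $\psi_0$. We state it in a form which also covers Theorem \ref{th:lip}.

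\begin{prop}\label{p:mult}
Let $0<\sigma<1$, $T=\theta^{1/\sigma}$ and $h\le\theta^\epsilon T^2$. Let $\psi=\chi\sum\beta_j\Pi_j$, where the $\beta_j$ are real, bounded and homogeneous of degree zero, and let $|\partial_\xi^\alpha\psi|\lesssim T^{-|\alpha|}$. Suppose that
\begin{equation}\label{sub}
\big|\{\omega\in\Sph:\ \beta_j(X,\omega)\ne0,\ |v\cdot\omega-v_0a_j(X,\omega)|\le\delta\}\big|\lesssim\delta^\sigma
\end{equation}
for all $X$, $j$, unit vectors $(v_0,v)$ and $\delta\ge T$. Then for measurable $E\subset[0,1]$,
\[
\int_E\Mc_\psi\,dt\lesssim\theta^{1/2}(|E|+hT^{-2}).
\]
The only bounds on the coefficients needed here are $|A_i|+|\nabla A_i|+h|\nabla^2A_i|\lesssim1$.
\end{prop}

\begin{prop}\label{p:simple}
Assume Condition $\mathrm D_m$. Let $\theta$ be small, $h\le\theta^{\mu+\epsilon}$ and $\theta^{\mu/2}\le\rho\lesssim1$. Then for measurable $E\subset[0,1]$,
\[
\int_E\Mc_{\psi_{j,\rho}}\,dt\lesssim\theta^{1/2-\epsilon/2}(|E|+h\theta^{-\mu}).
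\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{l:frozen}, the symbol $\psi_0$ satisfies \eqref{sub} with $\sigma=2/\mu$. So for small $\theta$ and $h\le\theta^{\mu+\epsilon}$, the decomposition \eqref{dec} gives
\[
\int_E\Mc_{\chi\Pi}\,dt\le C\theta^{1/2-\epsilon}(|E|+h\theta^{-\mu}).
\]
For $E=\{\Mc_{\chi\Pi}>2C\theta^{1/2-\epsilon}\}$ this implies $|E|\le h\theta^{-\mu-\epsilon}$. The last inequality is trivial if $h>\theta^{\mu+\epsilon}$. Since $\Mc_{\chi\Pi}\lesssim1$, we obtain $\int_0^1\Mc_{\chi\Pi}^{p_0}\,dt\lesssim h$ for $p_0>(\mu+\epsilon)/(1/2-\epsilon)$. By the choice of $\mu$ and $\epsilon$, this covers every $p_0>2m$.

Take $p_0=p(1-2/q)$ and interpolate with the $L^\infty L^2$ bound. By Duhamel's formula, for an arbitrary function $w$,
\begin{equation}\label{dyad}
\|\Op(\chi\Pi)w\|_{L^pL^q}\lesssim h^{-s}\big(\|w(0)\|_{L^2}+\|L_0w\|_{L^1L^2}\big).
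\end{equation}
This holds for $q=\infty$ as well.

Now let $u$ be arbitrary, let $\chi$ generate a dyadic partition of unity, and let $\tilde\chi$ be a radial cutoff equal to $1$ near the support of $\chi$ and supported in $1/3\le|\xi|\le3$. Apply \eqref{dyad} to $w=\tilde\chi(hD)u$. Up to a smoothing operator of size $O(h^\infty)$, the operator $\Op(\chi\Pi)$ equals $\tilde\chi(hD)\Op(\chi\Pi)$. So for $q<\infty$ the Littlewood--Paley inequality allows us to sum over dyadic $h$ in $\ell^2$. The standard commutator estimate
\[
\sum_hh^{-2s}\|[L_0,\tilde\chi(hD)]u\|_{L^2}^2\lesssim\|u\|_{H^s}^2
\]
bounds the sum by $\|u(0)\|_{H^s}+\|Lu\|_{L^1H^s}+\|u\|_{L^\infty H^s}$. The energy estimate in $H^s$ controls the last term and the low frequencies.

For $q=\infty$ we sum in $\ell^1$ instead. If equality holds in \eqref{adm}, we increase $p$ slightly and use H\"older's inequality in time.
\end{proof}

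\begin{proof}[Proof of Theorem \ref{th:lip}]
Mollify the $A_i$ at scale $h$, and form $L_0$ with the new coefficients. They satisfy the bounds required in Proposition \ref{p:mult}, and the eigenvalues change by $O(h)$. By Lemma \ref{l:frozen}, the proposition applies with $\psi=\chi$, $\sigma=1/m$ and $T=\theta^m$. The preceding argument, with $2m$ in place of $\mu$, gives \eqref{dyad} for $q=\infty$ and $p>4m$. It remains to note that
\[
\|L_0\tilde\chi(hD)u\|_{L^2}\lesssim\|Lu\|_{L^2}+\|u\|_{L^2}
\]
at each time, by Friedrichs' commutator lemma.
\end{proof}

\section{Estimates near multiple characteristics}

Here we prove Proposition \ref{p:mult}. Let $\zeta\in C_0^\infty(\R^n)$ equal $1$ near the origin. For $X=(t,x)$ and a measurable vector function $c(\xi)$, homogeneous of degree zero, define
\[
G_X[c](y)=\zeta\big((y-x)/T\big)g(y),\qquad \hat g(\xi)=e^{-ix\cdot\xi/h}\chi(\xi)c(\xi).
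\]
Let $\|c\|$ be the norm in $L^2(\Sph)$. The operator $(y-x)\cdot\nabla_y$ acts on $\chi c$ as $-n-\xi\cdot\nabla_\xi$, so it does not differentiate $c$. Since $h\le T$, the function $G=G_X[c]$ satisfies
\begin{equation}\label{G}
\|G\|_{L^2}+h\|\nabla G\|_{L^2}+\|(y-x)\cdot\nabla G\|_{L^2}\lesssim\|c\|.
\end{equation}

\begin{lemma}\label{l:scal}
Let $|t-t'|\le T$ and $d=|X-X'|>0$. Suppose that $A(X,\xi)c=a_j(X,\xi)c$, and put
\[
\ell(\xi)=d^{-1}\big((x-x')\cdot\xi-(t-t')a_j(X,\xi)\big).
\]
Then, for every $c'$,
\[
|\ip{U(t',t)G_X[c],G_{X'}[c']}|\lesssim(T+h/d)\,\|c/\ell\|\,\|c'\|.
\]
\end{lemma}

\begin{proof}
Write $Y=(y_0,y)$ for the space-time variable. Let $w$ and $w'$ be the solutions of $L_0w=0$ with data $G_X[c]$ at time $t$ and $G_{X'}[c']$ at time $t'$, respectively. Between these times, $w'$ is supported in $|Y-X'|\lesssim T$. So we may assume that $d\lesssim T$. The energy estimate and \eqref{G} give $\|\nabla_yw'\|_{L^2}\lesssim\|c'\|/h$.

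Put $Z=(Y-X)\cdot\nabla_Y$ and $Z'=(Y-X')\cdot\nabla_Y$. Then
\[
L_0Z'w'=-B_0w'-\sum(Z'A_i)\partial_{y_i}w'-(Z'B_0)w',
\]
which is $O(T\|c'\|/h)$ in $L^2$. Together with \eqref{G}, this shows that at time $t$
\[
\|Z'w'\|_{L^2}\lesssim(1+Td/h)\|c'\|,\qquad\|Zw\|_{L^2}\lesssim\|c\|.
\]
The product $\ip{w,w'}$ does not depend on time. Hence $\ip{Z'w,w'}+\ip{w,Z'w'}=-n\ip{w,w'}$, and at time $t$ we obtain
\begin{equation}\label{ZZ}
|\ip{(Z'-Z)w,w'}|\lesssim(1+Td/h)\|c\|\,\|c'\|.
\end{equation}

The field $Z'-Z=(X-X')\cdot\nabla_Y$ has constant coefficients. We eliminate the time derivative by the equation and freeze the $A_i$ at $X$. This gives, at time $t$,
\[
(Z'-Z)w=\zeta\Big(\frac{y-x}T\Big)\Big((x-x')\cdot\nabla-(t-t')\sum A_i(X)\partial_{y_i}\Big)g+R,
\]
where $\|R\|_{L^2}\lesssim(d/T+Td/h)\|c\|$. The operator applied to $g$ multiplies $\hat g$ by $id\ell/h$. So far $\chi$ and $c$ have been arbitrary. Apply \eqref{ZZ} with $\chi/|\xi|$ and $|\xi|c/\ell$ in their place in the definition of $w$. The main term then becomes $(id/h)G_X[c]$, and the lemma follows.
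\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mult}]
We treat each component of $\Op(\psi)u$ separately; let $\mathbf e$ be the corresponding basis vector. Choose a measurable $X(t)=(t,x(t))$ at which this component attains half of its supremum. Its value at $X$, multiplied by $(2\pi h)^{n/2}$, is $\ip{u(t),g_X}$, where $\hat g_X=e^{-ix\cdot\xi/h}\psi(X,\xi)\mathbf e$. For every $K$ the $L^2$ norm of $g_X$ on $|y-x|\gtrsim T$ is $O((h/T^2)^K)$, and so it is $O(\theta)$. We may therefore replace $g_X$ by $\sum_jG_X[c_{X,j}]$, where $c_{X,j}=\beta_j\Pi_j(X,\cdot)\mathbf e$.

Fix $j$ and put $e_t=U(0,t)G_{X(t)}[c_{X(t),j}]$. Let $0<|t-t'|\le T$, $d=|X(t)-X(t')|$ and $\delta=T+h/d$. Split $c_{X(t),j}=\sum_{i\ge0}c_i$, where $c_0$ is supported in $|\ell|\le\delta$ and $c_i$ in $2^{i-1}\delta<|\ell|\le2^i\delta$ on the sphere. Split $c_{X(t'),j}=\sum c'_{i'}$ in the same way, with the two points interchanged. By \eqref{sub}, $\|c_i\|^2+\|c_i'\|^2\lesssim(2^i\delta)^\sigma$. We apply Lemma \ref{l:scal} on the side with the larger index, and use unitarity if $i=i'=0$. Since $\sigma<1$,
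\[
|\ip{e_t,e_{t'}}|\lesssim\delta^\sigma\sum_{i,i'\ge0}2^{-\max(i,i')}2^{(i+i')\sigma/2}
\lesssim\theta+(h/|t-t'|)^\sigma .
\]
On an interval $J$ of length $T$, Lemma \ref{l:large} gives the bound $\theta^{1/2}(|E\cap J|+h/T)$. Summation over $O(1/T)$ intervals completes the proof.
\end{proof}

\section{Estimates for separated roots}

Here we prove Proposition \ref{p:simple}. Fix $j$ and $\rho$, write $\psi=\psi_{j,\rho}$, and set
\[
\nu=\frac{\epsilon}{320\mu},\qquad\delta=h^{1-\nu},\qquad k=\frac{\theta^{\mu-2}}\rho .
\]
The assumption $h\le\theta^{\mu+\epsilon}$ implies $\delta\le\rho^2$. With a small constant $c>0$, we divide $[0,1]$ into intervals $J$ as follows:
\begin{itemize}
\item[] \emph{Case A.} If $\theta>h^{1/(20\mu)}$, then $|J|=c\rho$.
\item[] \emph{Case B.} If $\theta\le h^{1/(20\mu)}$, then $|J|=c\rho h^\nu$.
\end{itemize}
In Case B we can afford small powers of $h$, because $h^{-4\nu}\le\theta^{-\epsilon/4}$. Fix one interval $J$, with left end $t_0$.

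\subsection*{Reduction to an oscillatory integral}
Let $a$ be the extension of $a_j$ given by Lemma \ref{l:cut}, multiplied by a radial cutoff in $C_0^\infty(\R^n\setminus0)$ equal to $1$ on $\Ac$. Then $\nabla a\in S(\rho)$ and $a\psi=\psi A$. Dividing $t-t_0$, $x$ and $\xi$ by $\rho$ replaces $h$ by $\hbar=h/\rho^2\le h^\nu$. It turns $S(\rho)$ into the usual class of symbols with bounded derivatives, and $a/\rho$ into a real symbol whose derivatives of positive order are bounded. By the symbolic calculus, $w=\Op(\psi)u$ satisfies
\[
\|(hD_t+a^W)w(t)\|_{L^2}\lesssim\rho\hbar=h/\rho,
\]
where $a^W$ is the Weyl quantization. Let $V(t)$ be the unitary propagator of $hD_t+a^W$ with $V(t_0)=\Id$. Then
\begin{equation}\label{duh}
w(t)=V(t)F(t),\qquad\|F(t_0)\|_{L^2}+\int_J\|F'(t)\|_{L^2}\,dt\lesssim1.
\end{equation}
The scalar symbol $\tilde\kappa=\tilde\chi(\kappa_{j,\rho/2}-\kappa_{j,4\rho})$ equals $1$ on the support of $\psi$. Hence $w=\Op(\tilde\kappa)w+O(h^\infty)$ in $L^2$.

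We use the classical short time parametrix for a real Hamiltonian whose derivatives of positive order are bounded (\cite{KK}, \cite[Chapter IV]{Ro}). On a fixed small time interval the eikonal equation has a global solution, with bounded derivatives of order at least two. The propagator, composed on the left with a pseudodifferential operator, equals a Fourier integral operator with this phase up to $O(\hbar^K)$ in $L^2$, for any $K$. Its amplitude is the finite sum given by the transport equations and the stationary phase expansion.

In the original variables, $\phi_t+a(X,\phi_x)=0$ and $\phi(t_0,x,\xi)=x\cdot\xi$. For $t\in J$,
\begin{equation}\label{phi}
|\phi_x-\xi|\lesssim c\rho,\quad|\phi_{x\xi}-\Id|\lesssim c,\quad
|\partial_{X,\xi}^\alpha\phi|\lesssim\rho^{2-|\alpha|}\ \ (|\alpha|\ge2),
\end{equation}
and $\Op(\tilde\kappa)V(t)F=(2\pi h)^{-n/2}\Ic\hat F+O(h^K)\|F\|_{L^2}$ in $L^2$, where
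\[
\Ic f(X)=\int e^{i\phi(X,\xi)/h}b(X,\xi)f(\xi)\,d\xi .
\]
The amplitude $b$ is supported where $1/4\le|\xi|\le4$ and $\xi/|\xi|$ belongs to
\[
\Omega_X=\{\omega\in\Sph:\ \rho/4\le\gamma_j(X,\phi_x(X,\omega))\le4\rho\}.
\]
For $1/5\le|\xi|\le5$ the phase is homogeneous of degree one, and each term of $b$ is a bounded homogeneous function times a fixed smooth function of $|\phi_x|$. Therefore
\begin{equation}\label{rad}
|(\xi\cdot\nabla_\xi)^lb|\lesssim1\quad\text{for every }l.
\end{equation}

Put $\Ic^*f(t)=\sup_x|\Ic f(t,x)|$. Since $|\nabla_xw|\lesssim h^{-n/2-1}$, averaging over balls of radius $h^2$ turns the $L^2$ errors into pointwise ones, and we get
\[
\Mc_\psi(t)\le\Ic^*[\hat F(t_0)](t)+\int_J\Ic^*[\hat F'(t')](t)\,dt'+O(h).
\]
By \eqref{duh}, and summation over $J$, it is enough to prove that
\begin{equation}\label{goal}
\int_E\Ic^*f\,dt\lesssim\theta^{1/2-\epsilon/2}\big(|E|+|J|\,h\theta^{-\mu}\big)
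\end{equation}
for $E\subset J$ and scalar $f$ with $\|f\|_{L^2}=1$.

Let $\Gamma_X$ be the set of $\omega\in\Omega_X$ such that $|\eta|\,|\nabla_\eta^2a_j(X,\eta)|>k$ at $\eta=\phi_x(X,\omega)$. The map $\xi\mapsto\phi_x$ is bi-Lipschitz, so Lemma \ref{l:flat} gives $|\Omega_X\setminus\Gamma_X|\lesssim\theta$. By the Cauchy--Schwarz inequality, these directions contribute $O(\theta^{1/2})$ to $\Ic f(X)$. From now on we restrict the integral to $\xi/|\xi|\in\Gamma_X$.

\subsection*{Refocusing of rays}
For $X,X'\in J\times\R^n$ write $g(\xi)=\phi(X,\xi)-\phi(X',\xi)$. Let $\Lambda\ge1$. We call $(X,\omega)$ \emph{$\Lambda$-regular} if
\[
|\nabla_X\phi_{\xi\xi}(X,\omega)|\le\Lambda,\qquad\rho|\nabla_X^2\phi_{\xi\xi}(X,\omega)|\le\Lambda .
\]
We call $\omega$ \emph{$\Lambda$-resonant} for $X,X'$ if both $(X,\omega)$ and $(X',\omega)$ are $\Lambda$-regular and
\[
|\nabla g(\omega)|\le\delta\Lambda,\qquad|\nabla^2g(\omega)|\le\delta\Lambda^2 .
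\]
Thus a resonance means that a pencil of rays issued from $X'$ nearly refocuses at $X$.

\begin{lemma}\label{l:col}
For every $\epsilon'>0$ and $\Lambda\ge1$, the pairs $(X,\omega)$ with $\omega\in\Gamma_X$ can be coloured measurably with $O(\theta^{-\epsilon'})$ colours so that the following holds. If $(X,\omega)$ and $(X',\omega)$ have the same colour and $\omega$ is $\Lambda$-resonant for $X,X'$, then $|t-t'|\le C\delta\Lambda^2/k$. The constants do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Since $|J|\lesssim\rho$, we may assume that $\delta\Lambda^2\le c_1k\rho$ with $c_1$ small. All irregular pairs receive one extra colour.

Fix $\omega$. By \eqref{phi} we can use $t$ and $z=\phi_\xi(X,\omega)$ as coordinates on $J\times\R^n$. Let $H(t,z)$ be the matrix $\phi_{\xi\xi}$ in these coordinates. Its derivatives of order $l$ are $O(\rho^{-l})$. At regular points the chain rule gives $|\nabla H|\lesssim\Lambda$ and $|\nabla^2H|\lesssim\Lambda/\rho$. Differentiating the eikonal equation in $\xi$, we see that $\partial_t+a_\eta\cdot\nabla_x$ annihilates $z$. A second differentiation gives
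\[
\partial_tH=-\phi_{x\xi}^{\top}\,a_{\eta\eta}(X,\phi_x)\,\phi_{x\xi}.
\]
Hence $|\partial_tH|\gtrsim k$ when $\omega\in\Gamma_X$.

Divide the space of values of $(z,H)$ into a grid of half-open boxes, with sides $\delta\Lambda$ in $z$ and $\delta\Lambda^2$ in $H$. The first component of the colour records the parities of the indices of the box containing $(z,H)$. Two resonant pairs with the same parities lie in the same box.

Let $(z_0,H_0)$ be the centre of the box of a regular pair. By Taylor's formula in $z$ and the inequality $\delta\le\rho^2$,
\[
|H(t,z_0)-H_0|+\rho\,|\partial_tH(t,z_0)-\partial_tH(t,z)|
\lesssim\delta\Lambda^2+(\delta\Lambda/\rho)^2\lesssim\delta\Lambda^2 .
\]
Since $c_1$ is small, some entry $y$ of the matrix $H(\cdot,z_0)-H_0$ satisfies
\begin{equation}\label{y}
|y(t)|\lesssim\delta\Lambda^2,\qquad|y'(t)|\ge3c_2k,
\end{equation}
with a fixed $c_2>0$. The position of the first such entry is the second component of the colour.

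Divide $J$ into $O((k\rho)^{-1/K})$ intervals on each of which $y'$ differs by at most $c_2k$ from its Taylor polynomial of degree $K-1$. The set where this polynomial has modulus at least $2c_2k$ consists of $O(1)$ intervals. In this way $\{|y'|\ge3c_2k\}$ is covered by $O((k\rho)^{-1/K})$ intervals on which $|y'|\ge c_2k$. Number them from left to right. The number of the first one containing $t$ is the third component of the colour.

If two resonant pairs have the same colour, then $t$ and $t'$ lie in one such interval, for the same function $y$. So \eqref{y} gives $|t-t'|\lesssim\delta\Lambda^2/k$. All these choices are Borel in $(X,\omega)$. Since $k\rho=\theta^{\mu-2}$, the number of colours is $O(\theta^{-\epsilon'})$ for large $K$.
\end{proof}

The next lemma shows that most directions at which $g$ is small are resonant.

\begin{lemma}\label{l:exc}
The set of $\omega\in\Omega_X\cap\Omega_{X'}$ which satisfy $|g(\omega)|\le\delta$ and are not $\Lambda$-resonant has measure $O(\rho^{-1}h^{-\nu}\Lambda^{-1})$ in Case A, and $O(\Lambda^{-1})$ in Case B.
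\end{lemma}

\begin{proof}
By homogeneity we may work in the shell $1\le|\xi|\le2$. The set in question is covered by $O(1)$ sets of the form
\begin{equation}\label{var}
\{|\varphi|\lesssim\beta,\ |\partial_{\xi_i}\varphi|\gtrsim\beta\Lambda\}.
\end{equation}
Here either $\varphi=g$ and $\beta=\delta$; or $\varphi$ is a first derivative of $g$ and $\beta=\delta\Lambda$; or $\varphi$ is an entry of $\nabla_X\phi_\xi$ or $\rho\nabla_X^2\phi_\xi$, taken at $X$ or $X'$, and $\beta=1$. In all cases $\beta\ge h$.

Suppose that on a tame open subset of a line in the direction $\xi_i$, the function $\varphi$ is within $O(h^2)$ in $C^1$ of a smooth tame function $\tilde\varphi$. There the set \eqref{var} lies in the analogous set for $\tilde\varphi$. That set consists of $O(1)$ intervals, each of length $O(1/\Lambda)$ by the mean value theorem. By Fubini's theorem it remains to find such approximations and to count them.

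In Case A, cut the part of the line in the shell into $O(\rho^{-1}h^{-\nu})$ segments of length at most $\rho h^\nu$, and use Taylor polynomials of a large fixed degree. By \eqref{phi} and $\rho\ge h^{1/2}$, the errors are $O(h^2)$.

In Case B we expand in time instead. Replace $\phi(t,x,\xi)$ by
\[
\sum_{l<K}\frac{(t-t_0)^l}{l!}\,\partial_t^l\phi(t_0,x,\xi),
\]
and do the same at $X'$. For derivatives of order at most four the error is $O(\rho^{-2}h^{\nu(K-4)})$, which is $O(h^2)$ for large $K$. By the eikonal equation, every derivative of $\phi$ at $t=t_0$ is a universal polynomial in $x$, $\xi$ and the derivatives of $a$ at $(t_0,x,\xi)$. Consider the tame open set
\[
\{\xi:\ \gamma_j(t_0,x,\xi)>\rho/8,\ \ \gamma_j(t_0,x',\xi)>\rho/8\}.
\]
It contains the cone over $\Omega_X\cap\Omega_{X'}$, by \eqref{phi} and the smallness of $c$. On this set, within the shell, $a=a_j$ is a simple root of $\det(\tau-A)$. By implicit differentiation, its derivatives in $(X,\xi)$ at a fixed space-time point are rational functions of $(\xi,a_j)$ of bounded degree. So they are tame in $\xi$, and a single approximation serves for the whole line.
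\end{proof}

In Case A we also need an estimate without any loss for nearby times.

\begin{lemma}\label{l:near}
In Case A, if $0<|t-t'|\le h^{1/3}$, then for all $\beta>0$,
\[
|\{\omega\in\Gamma_X:\ |g(\omega)|\le\beta\}|\lesssim\big(\beta/(k|t-t'|)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We again work in the shell $1\le|\xi|\le2$, and we may assume that $\beta\le k|t-t'|$. Suppose that $|x-x'|\ge C(1+k)|t-t'|$ with $C$ large. By \eqref{phi}, the derivative of $g$ in the direction of $x-x'$ is at least $|x-x'|/2$, and the measure is $O(\beta/(k|t-t'|))$.

Otherwise $|X-X'|\lesssim|t-t'|/\rho$, because $k\le1/\rho$. In the variable $\eta=\phi_x(X,\xi)$, Taylor's formula in $X$ and \eqref{phi} give
\[
g=(x-x')\cdot\eta-(t-t')a(X,\eta)+R,\qquad|\nabla_\eta^2R|\lesssim|t-t'|^2\rho^{-4}.
\]
Now $k\rho^4\ge\theta^{5\mu/2}\ge h^{1/8}$, so $|\nabla^2_\eta R|=o(k|t-t'|)$. Let $\Ec$ be the finite set of directions from Section 6. The relevant $\eta$ lie in the union, over $e\in\Ec$, of the tame sets
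\[
\{1/2\le|\eta|\le3,\ \ \gamma_j(X,\eta)\ge\rho/4,\ \ |\partial_e^2a_j(X,\eta)|\gtrsim k\}.
\]
A line in the direction $e$ meets such a set in $O(1)$ intervals. On each of them $|\partial_e^2g|\gtrsim k|t-t'|$, which gives the claim.
\end{proof}

\subsection*{Proof of \eqref{goal}}
In Case A use the colouring of Lemma \ref{l:col} with $\Lambda=h^{-1/4}$. In Case B use the common refinement of the colourings with $\Lambda=h^{-i\nu}$, $0\le i\le\lceil1/\nu\rceil$. For $\epsilon'$ small enough there are $O(\theta^{-\epsilon/4})$ colours in all.

Choose a measurable $X(t)=(t,x(t))$ at which $|\Ic f|$ attains half of its supremum. The part of $\Ic f(X(t))$ belonging to a fixed colour is $\ip{f,e_t}$, where $e_t$ is the function $e^{-i\phi/h}\bar b$ at $X(t)$, restricted to the directions in $\Gamma_{X(t)}$ of that colour. These restrictions are conic. So by \eqref{rad} we can integrate by parts in $|\xi|$, and for every $K$
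\begin{equation}\label{gram}
|\ip{e_t,e_{t'}}|\lesssim\int_W(1+|g|/h)^{-K}d\omega .
\end{equation}
Here $W$ is the set of directions having the fixed colour at both $X(t)$ and $X(t')$. For large $K$ the integral is at most $Ch+|W\cap\{|g|\le\delta\}|$. If $|t-t'|>C\delta\Lambda^2/k$ for one of the chosen $\Lambda$, then $W$ contains no $\Lambda$-resonant direction, and Lemma \ref{l:exc} applies.

In Case A we have $\rho\ge h^{1/40}$, $k\gtrsim h^{1/20}$ and $\nu\le1/20$. Hence $C\delta\Lambda^2/k<h^{1/3}$ and $\rho^{-1}h^{-\nu}\Lambda^{-1}\le\theta$. So \eqref{gram} is $O(\theta)$ when $|t-t'|>h^{1/3}$. For the remaining pairs we apply Lemma \ref{l:near} with $\beta=2^ih$, $i\ge0$, and sum. Altogether,
\[
|\ip{e_t,e_{t'}}|\lesssim\theta+\big(h/(k|t-t'|)\big)^{1/2}.
\]

In Case B take the largest of the chosen $\Lambda$ for which $|t-t'|>C\delta\Lambda^2/k$. Either $\Lambda\ge1/h$, or this inequality fails for $\Lambda h^{-\nu}$. In both situations,
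\[
|\ip{e_t,e_{t'}}|\lesssim h+\Lambda^{-1}\lesssim\theta+\big(h^{1-3\nu}/(k|t-t'|)\big)^{1/2}.
\]
If there is no such $\Lambda$, the right-hand side is bounded below and the estimate is trivial.

Now apply Lemma \ref{l:large} with $\sigma=1/2$, and note that $(k\theta^2)^{-1}=\rho\theta^{-\mu}$. Each colour contributes at most a constant times
\[
\theta^{1/2}\big(|E|+|J|h\theta^{-\mu}\big)\quad\text{or}\quad
\theta^{1/2}\big(|E|+h^{-4\nu}|J|h\theta^{-\mu}\big)
\]
in Cases A and B, respectively. Since $h^{-4\nu}\le\theta^{-\epsilon/4}$ in Case B, summation over the colours gives \eqref{goal}. Proposition \ref{p:simple} is proved. \qed

\section{Auxiliary results}

We now prove the facts about the symbol which were used above. Let $\Ec$ be a finite set of unit vectors on which no nonzero homogeneous polynomial of degree at most $N$ vanishes identically. Let $V_0$ exceed twice the Lipschitz constants of all the $a_j$ in $\xi$. By Condition $\mathrm D_m$ and compactness, for $A\in\Kc$, $|v|\le V_0$ and $\xi\in\Ac$ there is $e\in\Ec$ such that
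\begin{equation}\label{type}
\max_{0\le l\le m}|\partial_e^lQ_{A,v}(\xi)|\ge c_0,
\end{equation}
with a uniform $c_0>0$. All norms on polynomials of degree at most $N$ are equivalent, so \eqref{type} implies
\begin{equation}\label{seg}
\max_{0\le\lambda'\le\lambda}|Q_{A,v}(\xi+\lambda'e)|\gtrsim\lambda^m,\qquad0<\lambda\le1 .
\end{equation}
On the other hand, factoring $P_A$ shows that for $|v|\le V_0$ and $\xi\in\Ac$,
\begin{equation}\label{fact}
|Q_{A,v}(\xi)|\lesssim|v\cdot\xi-a_j|\,\big(|v\cdot\xi-a_j|+\gamma_j\big).
\end{equation}
Indeed, either the eigenvalue nearest to $a_j$ is another root of $P_A$, or it is one of the $r$ zero eigenvalues, and then $\gamma_j\gtrsim1$.

\begin{lemma}\label{l:frozen}
Assume Condition $\mathrm D_m$. Let $(v_0,v)$ be a unit vector and $\ell(\xi)=v\cdot\xi-v_0a_j(X,\xi)$. Then, uniformly in $X$ and $(v_0,v)$, on $\Ac$ and hence on $\Sph$,
\[
|\{|\ell|\le\delta\}|\lesssim\delta^{1/m},\qquad
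|\{|\ell|\le\delta,\ \gamma_j\le\delta\}|\lesssim\delta^{2/m}.
\]
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. If $|v|\ge V_0|v_0|$, then $\ell$ increases at a rate bounded below in the direction $v$, and both measures are $O(\delta)$. Otherwise $|v_0|\gtrsim1$. By \eqref{fact}, the two sets lie in $\{|Q_{A,v/v_0}|\lesssim\beta\}$, with $\beta=\delta$ and $\beta=\delta^2$, respectively. Split this set according to the direction $e$ in \eqref{type}. Each part is tame, and by \eqref{seg} its segments in the direction $e$ have length $O(\beta^{1/m})$.
\end{proof}

The following lemma is the source of the factor $1/\rho$ in the curvature.

\begin{lemma}\label{l:flat}
Assume Condition $\mathrm D_m$. Let $\mu>m$, let $\theta$ be small, and let $\rho\ge\theta^{\mu/2}$ and $k=\theta^{\mu-2}/\rho$. Then, uniformly in $X$,
\[
\big|\{\eta\in\Ac:\ 0<\gamma_j(X,\eta)\le4\rho,\ \ |\eta|\,|\nabla_\eta^2a_j(X,\eta)|\le k\}\big|\lesssim\theta .
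\]
\end{lemma}

\begin{proof}
For $\eta$ in this set put $v=\nabla_\eta a_j(X,\eta)$. By Euler's identity, $v\cdot\xi$ is the first order Taylor polynomial of $a_j$ at $\eta$. Split the set according to the direction $e$ for which \eqref{type} holds at $\eta$ with this $v$. Each part is tame, so it suffices to show that it contains no segment $[\eta,\eta+\theta e]$. On such a segment,
\[
|a_j-v\cdot\xi|\lesssim k\theta^2=\theta^\mu/\rho\le\rho .
\]
Then \eqref{fact} gives $|Q_{A,v}|\lesssim\theta^\mu$ there. For small $\theta$ this contradicts \eqref{seg}.
\end{proof}

\begin{lemma}\label{l:cut}
For $0<\rho\lesssim1$ there exist functions $\kappa_{j,\rho}$ with the properties stated in Section 3. There is also a real function $a$, homogeneous of degree one, such that $a=a_j$ where $\gamma_j\ge\rho/8$ and $\nabla_{X,\xi}\,a\in S(\rho)$ on $\Ac$.
\end{lemma}

\begin{proof}
Mollify $\gamma_j$ and $a_j$ in $(X,\xi)$ at a scale which is a small multiple of $\rho$. Restrict the results to $|\xi|=1$ and extend them by homogeneity. We obtain functions $\gamma^\rho$ and $a^\rho$ with gradients in $S(\rho)$, such that $|\gamma^\rho-\gamma_j|\le\rho/10$ and $|a^\rho-a_j|\lesssim\rho$ on $\Ac$. Let $\kappa_{j,\rho}$ be a smooth function of $\gamma^\rho/\rho$ which increases from $0$ to $1$ on $[0.6,0.9]$.

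Where $\gamma_j\gtrsim\rho$, the projection $\Pi_j$ is the integral of the resolvent over a circle of radius comparable to $\rho$. Hence $\Pi_j$ and $\nabla a_j=\operatorname{tr}(\Pi_j\nabla A)$ satisfy the estimates of $S(\rho)$ there. It remains to put $a=a^\rho+\kappa_{j,\rho/8}(a_j-a^\rho)$.
\end{proof}

\section{Necessary conditions}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
(a) Let $\tau-v\cdot\xi$ divide $\det(\tau-A^0(\xi))$, where $A^0\in\Kc$. The vector $v$ is real, and the kernel of $A^0(\xi)-v\cdot\xi$ has constant positive dimension on some ball away from the origin. So there is a Schwartz function $f\ne0$, with Fourier transform supported in this ball, such that $\sum(A_i^0-v_i)\partial_{x_i}f=0$. Choose a point at which the symbol is within $h^{1/2}$ of $A^0$, and translate it to the origin. Put
\[
u(t,x)=h^{-n/2}f\big((x-vt)/h\big)\,\zeta_0(t/h^{1/2}),
\]
where $\zeta_0\in C_0^\infty(\R)$ and $\zeta_0(0)=1$. Then $Lu$ is supported in $|t|\lesssim h^{1/2}$, and $\|Lu(t)\|_{H^s}\lesssim h^{-s-1/2}$. Thus the right-hand side of \eqref{str} is $O(h^{-s})$. The left-hand side is comparable to
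\[
h^{-n(1/2-1/q)+1/(2p)}=h^{-s-1/(2p)},
\]
and \eqref{str} fails as $h\to0$.

(b) Let $A_1$ have entries $1$ in the positions $(i,l)$ with $i+l=N$, and let $A_2$ have entries $1$ in the positions with $i+l=N+1$. Let all other entries and all other coefficients vanish. Then $\det A(\xi)=\pm\xi_2^N$, and $0$ is a simple eigenvalue of $A_1=A(\xi^0)$, where $\xi^0=(1,0,\dots,0)$.

Suppose that $\det(\tau-A(\xi))=(\tau-v\cdot\xi)R(\tau,\xi)$. Setting $\tau=0$, we find that $v\cdot\xi$ is a multiple of $\xi_2$ and $R(0,\xi)$ is a multiple of $\xi_2^{N-1}$. Both factors then vanish at $(0,\xi^0)$, which contradicts the simplicity of the eigenvalue. So there is no linear factor.

Near $\xi^0$ this eigenvalue continues to a smooth function $a(\xi)$, and $a(\xi)=O(|\xi_2|^N)$ because the other eigenvalues stay away from zero. Let $\hat f$ be a smooth unit eigenvector for $a$, multiplied by the indicator function of
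\[
\{|\xi-\xi^0|\le c,\ |\xi_2|\le h^{1/N}\},
\]
with $c$ small, and let $u$ solve $Lu=0$, $u(0)=f$. The phase $(x\cdot\xi-ta(\xi))/h$ is small when $0\le t\le c$, $|x_2|\le ch^{1-1/N}$ and $|x_i|\le ch$ for $i\ne2$. Therefore
\[
\|u\|_{L^p([0,1];L^q)}\gtrsim h^{-(n-1/N)(1/2-1/q)}\|f\|_{L^2}.
\]
Estimate \eqref{str} bounds the same norm by $Ch^{-s}\|f\|_{L^2}$. Letting $h\to0$, we obtain $N/p+1/q\le1/2$.
\end{proof}

\end{document}
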